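\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\inter}{\mathrm{int}\,}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\numberwithin{equation}{section}

\begin{document}
\title[Incident pairs and rigidity of proper domains]{Incident pairs and the rigidity of proper domains in real, complex and quaternionic Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
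We show that every proper almost--homogeneous domain in the Grassmannian of $p$--planes in $\K^{p+q}$, where $\K=\R,\C,\HH$ and $p,q\geq2$, is a matrix ball. This proves a conjecture of van Limbeek and Zimmer, without assuming convexity, discreteness or cocompactness. We also show that, outside four families, a flag manifold which is not a Nagano space contains no proper almost--homogeneous domain.
\end{abstract}
\maketitle

\section{Introduction}
There are several senses in which a domain $\Omega$ in a flag manifold $G/P$ can have many symmetries. Let $\Aut(\Omega)$ be its stabiliser in $G$. The domain is \emph{divisible} if a discrete subgroup of $\Aut(\Omega)$ acts cocompactly on it, \emph{quasi--homogeneous} if $\Aut(\Omega)$ does, and \emph{almost--homogeneous} if each point of $\p\Omega$ is a limit of an $\Aut(\Omega)$--orbit in $\Omega$. Each condition implies the next \cite{G1}. We consider \emph{proper} domains, which are those bounded in an affine chart. Real projective space contains many proper divisible domains which are not symmetric \cite{Ben}.

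Other flag manifolds are expected to be rigid. Van Limbeek and Zimmer \cite{LZ} proved that a convex divisible domain in $\Gr_p(\R^{2p})$, $p\geq2$, is symmetric. They conjectured the same for $\Gr_p(\K^{p+q})$, where $\K=\R,\C,\HH$ and $p,q\geq2$. For $\K=\C$ this follows from a theorem of Frankel \cite{Fr}. For $\K=\HH$ his argument only shows that $\Aut(\Omega)$ is not discrete (see \cite{LZ}). Zimmer \cite{Z} excluded proper quasi--homogeneous domains when $G$ is simple and $P$ is not maximal. Proper almost--homogeneous domains were classified by Galiay \cite{G1} in Shilov boundaries of tube type, and by Chalumeau and Galiay \cite{CG} in the Einstein universes, which include $\Gr_2(\R^4)$. The general form of the problem is Conjecture 1.9 of \cite{G2}. Its first part says that such domains only exist in Nagano spaces, where $P$ has abelian nilradical. Its second part says that, with exceptions in rank one, they are the symmetric domains of \cite{Nag}.

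Our approach uses a manifold which also appears in a compactification of Einstein metrics due to Dunajski, Gover and Waterhouse \cite{DGW}. In their model, the manifold of non--incident pairs (point, hyperplane) is compactified by attaching the incident pairs, which form a para--CR manifold. We shall map the boundary of a domain in a Grassmannian to this manifold. A splitting similar to the one which defines the metric in \cite{DGW} gives a parallelism between boundary points, and its holonomy around a triangle is a pseudo--reflection. We shall show that these pseudo--reflections preserve the faces of the domain, and that this forces the domain to be a ball.

The plan is the following. In \S\ref{sec2} we shall describe the two model geometries, and prove the first part of Galiay's conjecture outside four families (Theorem \ref{theoB}). In \S\ref{sec3} we shall attach a compact set of incident pairs to an almost--homogeneous domain in a Grassmannian. In \S\ref{sec4} we shall use its holonomy to prove the second part of the conjecture for all real, complex and quaternionic Grassmannians with $p,q\geq2$ (Theorem \ref{main}). This contains the conjecture of \cite{LZ}. The cases we do not settle are listed in \S\ref{last}.

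\section{Proper domains and incident pairs}\label{sec2}
Let $X=G/P$ be a flag manifold of a real simple Lie group, and let $X^*$ be the opposite flag manifold.
\begin{defi}
The dual of a domain (a connected open set) $\Omega\subset X$ is the set $\Omega^*$ of points of $X^*$ transverse to all points of $\Omega$. The domain is proper if $\Omega^*$ has non--empty interior.
\end{defi}
This agrees with the definition above, and $\Omega^*$ is compact \cite{Z}. Moving a non--transverse pair by elements of $G$ near the identity shows that
\begin{equation}\label{closure}
\text{if $A\subset X$ is transverse to $A'\subset X^*$, then $\ov{A}$ is transverse to $\inter A'$.}
\end{equation}
If $\gamma_k\in\Aut(\Omega)$, $y\in\Omega$ and $\gamma_ky\to z\in\p\Omega$, then $\gamma_k$ leaves every compact set. Otherwise a subsequence of $\gamma_k^{-1}z$ would tend to $y$, and $z$ would be in $\Omega$.

We call $x\in\p\Omega$ an \emph{inner point} if it lies on the boundary of a coordinate ball contained in $\Omega$, and write $\nu$ for the conormal of this ball at $x$. Inner points are dense in $\p\Omega$, and $\nu$ annihilates every submanifold through $x$ which is disjoint from $\Omega$.

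\subsection{Example: Matrix balls}
Let $V$ be a right $\K$--vector space of dimension $d=p+q$, and let $G=PGL(V)$. Then $X=\Gr_p(V)$, $X^*=\Gr_q(V)$, and two planes are transverse if they do not meet. A \emph{matrix ball} is the set of $p$--planes on which a Hermitian form of signature $(p,q)$ is positive definite. It is a proper homogeneous domain, and a model of a Riemannian symmetric space.

A \emph{photon} is the set of $p$--planes between a fixed $(p-1)$--plane and a fixed $(p+1)$--plane. It is a copy of $\K\PP^1$, and we call a photon with one point removed an \emph{affine line}. Every $q$--plane meets some member of a given photon, so by (\ref{closure}) a proper domain contains no affine line.

\subsection{Example: The manifold of incident pairs}\label{pairs}
Let $\mathcal Z$ be the manifold of pairs $\lambda=(v,H)$, where $v\subset H\subset V$ are a line and a hyperplane, and set $U_\lambda=H/v$. For $\K=\R$ this is the boundary attached in \cite{DGW} to the Einstein manifold $M=SL(d)/GL(d-1)$ of non--incident pairs.

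We call $\lambda_1,\lambda_2\in\mathcal Z$ \emph{opposite} if neither $(v_1,H_2)$ nor $(v_2,H_1)$ is incident. Then $H_1\cap H_2$ splits both sequences $0\to v_i\to H_i\to U_{\lambda_i}\to0$, and so gives an isomorphism $U_{\lambda_1}\cong U_{\lambda_2}$. We call it the \emph{perspectivity}.

Fix $\lambda_0$, and write $V=\K\oplus U\oplus\K$, so that $v_0=(1,0,0)\K$, $H_0=\K\oplus U\oplus0$ and $U=U_{\lambda_0}$. The pairs opposite to $\lambda_0$ have coordinates $(t,u,f)\in\K\times U\times U^*$, where
\[
v=(t,u,1)\K,\qquad H=\ker\phi,\qquad \phi(t',u',s')=t'-ts'-f(u'-us').
\]
For $\K=\R$ the contact form is $dt-f(du)$, and the conformal structure of \cite{DGW} on the contact distribution is $df\odot du$. We identify each $U_\lambda$ with $U$ by the perspectivity, which sends $w\in U$ to $(fw,w,0)$.

For two such pairs write $\Delta u=u_2-u_1$, and similarly for the other coordinates. They are opposite when $\phi_1(t_2,u_2,1)$ and
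\begin{equation}\label{rho}
\rho=\phi_2(t_1,u_1,1)=-\Delta t+f_2(\Delta u)
\end{equation}
are both non--zero. The vector $(f_1w,w,0)+(t_1,u_1,1)\rho^{-1}\Delta f(w)$ then lies in $H_1\cap H_2$. Reducing it modulo $v_2$ shows that the holonomy of the perspectivities around the triangle $\lambda_0\lambda_1\lambda_2$ is
\begin{equation}\label{hol}
R=1-\Delta u\,\rho^{-1}\Delta f\ \in GL(U).
\end{equation}
If $\Delta u$ and $\Delta f$ are non--zero, this is a pseudo--reflection with \emph{centre} $\Delta u\,\K$ and \emph{axis} $\ker\Delta f$.

\subsection{Flag manifolds without proper domains}
Let $P$ be the maximal parabolic subgroup defined by a simple restricted root $\alpha$ of $G$. Grade $\g=\oplus\g_j$ by the coefficient of $\alpha$. The space $\g_{-1}$ defines an invariant bracket--generating distribution $\mathcal D$ on $X$. Let $\theta$ be the dominant root in the Weyl orbit of $\alpha$.
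\begin{theo}\label{theoB}
If $X$ contains a proper almost--homogeneous domain, then $\alpha$ has coefficient $1$ in $\theta$. Thus either $X$ is a Nagano space, or the restricted root system and the root $\alpha$ are one of
\[
(B_n,\alpha_n),\qquad(C_n,\alpha_1),\qquad(BC_n,\alpha_1),\qquad(BC_n,\alpha_n).
\]
\end{theo}
\begin{proof}
There is an irreducible representation $\mathbb V$, whose highest restricted weight $\omega$ is a multiple of the fundamental weight of $\alpha$, such that $X\subset\PP(\mathbb V)$ is the orbit of the highest weight line $o$, $X^*\subset\PP(\mathbb V^*)$, and transversality means $\xi(x)\neq0$. Every non--empty open subset of $X^*$ spans $\mathbb V^*$ (see \cite{Z}). Suppose that $\alpha$ has coefficient $c\geq2$ in $\theta$. We shall show that $\nu$ annihilates $\mathcal D$ at every inner point $x$.

Write $x=\lim\gamma_ky$, and take Cartan decompositions $\gamma_k=\kappa_k\exp(A_k)\kappa_k'$. After passing to a subsequence and moving $\Omega$, we can assume that $\kappa_k\to1$, that $\kappa'_k$ converges, and that $\delta(A_k)$ converges in $[0,\infty]$ for every simple root $\delta$. Define $Z\neq0$ by $\delta(Z)=1$ if this limit is infinite, and $\delta(Z)=0$ otherwise. Let $\mathbb V^+$ be the highest eigenspace of $Z$, and let $\mathbb V^>$ be the sum of all eigenspaces but the lowest.

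After rescaling, $\gamma_k$ tends to an endomorphism $S$ with image $\mathbb V^+$, and $\gamma_k^{-1}$ tends to an endomorphism $S'$ with kernel $\mathbb V^>$. For generic $\xi\in\inter\Omega^*$ both $\xi\circ S$ and $\xi\circ S'$ are non--zero, and so belong to $\Omega^*$. Hence $x=[Sy]\in\PP(\mathbb V^+)$, and $\Omega$ is disjoint from $\PP(\mathbb V^>)$. By the Bruhat decomposition $X\cap\PP(\mathbb V^+)$ is the orbit of $o$ under the centraliser of $Z$, so we can assume that $x=o$.

Let $\beta$ be the highest restricted root in $\g_1$. It is the image of $\alpha$ under the longest Weyl element of $\g_0$. Set $N=\langle\omega,\alpha^\vee\rangle$. If $r$ is in the root space of $-\beta$, the curve $\exp(sr)o$ only involves the weights $\omega-j\beta$ with $0\leq j\leq N$. The representation also has the weight $s_\theta\omega=\omega-cN\theta$, which is strictly smaller on $Z$, because $\theta(Z)\geq\beta(Z)$ and $\theta(Z)>0$. The curve therefore lies in $\PP(\mathbb V^>)$. So do its images under the minimal parabolic subgroup, which fixes $o$ and preserves $\mathbb V^>$. The tangent vectors of these curves span $\mathcal D_o$, so $\nu$ annihilates $\mathcal D_o$.

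A theorem of Bony \cite{Bony} states that if a smooth vector field is annihilated by the conormals of all balls touching a closed set from outside, then its flow preserves that set. Thus $X\setminus\Omega$ is preserved by all flows tangent to $\mathcal D$. By Chow's theorem it is empty or equal to $X$, which is a contradiction. The list follows by inspecting the highest long and short roots.
\end{proof}

\section{The boundary of a domain in terms of incident pairs}\label{sec3}
From now on $X=\Gr_p(V)$. We first record how sequences of automorphisms degenerate. Arguments of this kind are standard, see \cite{LZ,G1}.
\begin{lemma}\label{limit}
Let $p,q\geq1$, let $D\subset\Gr_q(V)$ be compact with non--empty interior, and let $B$ be the open set of $p$--planes transverse to $D$. Let $\gamma_k$ be an unbounded sequence in $PGL(V)$ which preserves $D$. After passing to a subsequence, there is a non--trivial flag $\{E_j\}_{j\in I}$, with $\dim E_j=j$ and $0,d\in I$, which has the following properties. Here $a<b$ and $a'<b'$ are consecutive in $I$, with $a\leq p\leq b$ and $a'\leq q\leq b'$.
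\begin{enumerate}
\item $\gamma_k$ converges locally uniformly on $B$ to an open map $\gamma_\infty$ into the manifold of $p$--planes between $E_a$ and $E_b$.
\item If $\xi\in D$ meets $\gamma_\infty(x)$, then $\xi\cap E_a\neq0$ or $\xi+E_b\neq V$.
\item $D$ contains a non--empty open set of $q$--planes between $E_{a'}$ and $E_{b'}$. These meet every $\gamma_\infty(x)$.
\end{enumerate}
In particular the stabiliser of $D$ acts properly on $B$.
\end{lemma}
\begin{proof}
Write $\gamma_k=\kappa_k\,\mathrm{diag}(\sigma_1,\dots,\sigma_d)\,\kappa_k'$, with $\kappa_k,\kappa'_k$ unitary and $\sigma_1\geq\dots\geq\sigma_d>0$. We can assume that $\kappa_k,\kappa_k'$ converge, and that each $\sigma_j/\sigma_{j+1}$ converges in $[1,\infty]$. Let $I$ consist of $0$, $d$ and those $j$ for which the limit is infinite. The limits of $\kappa_k$ and $\kappa'_k$ give flags $E_j$ of dimension $j$, and $E_j'$ of codimension $j$. For consecutive $a<b$ the rescaled diagonal blocks tend to an isomorphism $m:E'_a/E'_b\to E_b/E_a$.

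Let $x$ be a plane with $x\cap E'_b=0$ and $x+E'_a=V$. Writing $x$ as a graph shows that $\gamma_kx$ converges, locally uniformly in $x$, to the plane between $E_a$ and $E_b$ which corresponds under $m$ to the image of $x\cap E_a'$. The same holds for $\gamma_k^{-1}$, with the flags exchanged and $m^{-1}$ in place of $m$.

Applying this to generic planes of $\inter D$ gives the first part of (3). The second part holds because both planes are incident with a non--trivial $E_j$.

Now take $\xi\in D$ with $\xi\cap E_a=0$ and $\xi+E_b=V$, as is true for generic $\xi$. Then $\gamma_k^{-1}\xi$ tends to some $\xi'\in D$ between $E'_b$ and $E_a'$. Each $x\in B$ is transverse to $\xi'$, so $x\cap E_b'=0$ and $x+E_a'=V$, which gives (1). Moreover $x\cap E'_a$ and $\xi'$ have complementary images in $E'_a/E'_b$. Applying $m$ shows that $\gamma_\infty(x)\cap\xi=0$, which gives (2). Finally $\gamma_\infty(B)\cap B=\emptyset$ by (3), and this is properness.
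\end{proof}

For the rest of the paper $p,q\geq2$, and $\Omega\subset\Gr_p(V)$ is proper and almost--homogeneous. Taking annihilators exchanges $p$ with $q$, and lines with hyperplanes. We refer to this as \emph{duality}.

For $\lambda=(v,H)\in\mathcal Z$ let $Y_\lambda$ and $Y_\lambda^*$ be the manifolds of $p$--planes and $q$--planes between $v$ and $H$. We also regard these planes as subspaces of $U_\lambda$. If a plane $z$ neither contains $v$ nor lies in $H$, we set
\[
\pi_\lambda(z)=v+(z\cap H).
\]
If $\xi\in Y^*_\lambda$ and $\pi_\lambda(x)$ is defined, then
\begin{equation}\label{trans}
x\oplus\xi=V\quad\Longleftrightarrow\quad\pi_\lambda(x)\text{ and }\xi\text{ are complementary in }U_\lambda,
\end{equation}
and the same holds with $p$ and $q$ exchanged.

\begin{prop}\label{Lambda}
There is a compact set $\Lambda\subset\mathcal Z$ such that $\p\Omega\subset\bigcup_{\lambda\in\Lambda}Y_\lambda$, and for each $\lambda\in\Lambda$:
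\begin{enumerate}
\item $\Omega^*$ meets $Y_\lambda^*$. In particular $\pi_\lambda$ is defined on $\Omega$, and $Y_\lambda\cap\Omega=\emptyset$.
\item $\pi_\lambda(\Omega)\subset\p\Omega$.
\item $\pi_\lambda(\xi)\in\Omega^*$ for every $\xi\in\Omega^*$ at which $\pi_\lambda$ is defined.
\end{enumerate}
\end{prop}
\begin{proof}
By duality we can assume that $p\leq q$. A \emph{support} at $z\in\p\Omega$ is a plane of $\Omega^*$ which meets $z$. Each $z\in\p\Omega$ is of the form $\gamma_\infty(y)$ in Lemma \ref{limit}, with $D=\Omega^*$, $y\in\Omega$ and $\gamma_k\in\Aut(\Omega)$. So supports exist.

Let $x$ be an inner point. Its conormal on $T_xX=\Hom(x,V/x)$ is $\nu(A)=\re\mathrm{tr}(NA)$ for some non--zero $N\in\Hom(V/x,x)$. Let $\xi$ be a support at $x$. For any line $v\subset x\cap\xi$ the $p$--planes containing $v$ avoid $\Omega$, so $\mathrm{im}\,N=v$. For any hyperplane $H\supset x+\xi$ the $p$--planes inside $H$ avoid $\Omega$, so $\ker N=H/x$. Thus there is a pair $\lambda=(v,H)$ such that every support at $x$ has $x\cap\xi=v$ and $x+\xi=H$. This gives (1) for $\lambda$.

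A $q$--plane which contains $v$, or lies in $H$, meets $x$. Together with (\ref{trans}) this shows:
\begin{equation}\label{dagger}
\begin{gathered}
\text{if $\xi\in\Omega^*$ contains $v$ or lies in $H$,}\\
\text{then $z\cap\xi=v$ and $z+\xi=H$ for all $z\in\pi_\lambda(\Omega)$.}
\end{gathered}
\end{equation}
The set $\pi_\lambda(\Omega)$ is open and connected in $Y_\lambda$, and it contains $x$. Indeed, write $x=v\oplus x'$ and take a line $e\not\subset H$. The photon between $x'$ and $x+e$ is not annihilated by $\nu$, so it enters $\Omega$, and $\pi_\lambda$ maps its points in $\Omega$ to $x$.

Let $z\in\pi_\lambda(\Omega)\cap\p\Omega$, and write $z=\gamma_\infty(y)$. We claim that $(E_a,E_b)=(v,H)$. No $j\in I$ satisfies $p\leq j\leq q$. Otherwise $z$ would lie in a plane of $\Omega^*$, whereas it shares a $(p-1)$--plane with a member of $\Omega$. Therefore
\[
a=a'<p\leq q<b=b'.
\]
Apply Lemma \ref{limit}(2) to a plane of $\Omega^*\cap Y_\lambda^*$. By (\ref{dagger}) we get $v\subset E_a$ or $E_b\subset H$. So (\ref{dagger}) applies to all the planes $\xi$ in Lemma \ref{limit}(3), and gives $E_a\subset v$ and $H\subset E_b$. These planes form an open set between $E_a$ and $E_b$, and they all contain $v$ and lie in $H$. As $a<q<b$, this forces $v\subset E_a$ and $E_b\subset H$, which proves the claim.

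By Lemma \ref{limit}(1), a neighbourhood of $z$ in $Y_\lambda$ lies in $\ov\Omega$. Thus $\pi_\lambda(\Omega)\cap\p\Omega$ is non--empty, open and closed in $\pi_\lambda(\Omega)$, which gives (2). By Lemma \ref{limit}(2), a plane $\xi\in\Omega^*$ at which $\pi_\lambda$ is defined is transverse to every $z\in\pi_\lambda(\Omega)$. Two applications of (\ref{trans}) now give (3).

Let $\Lambda$ be the closure of the set of pairs obtained from inner points. Properties (1)--(3) pass to limits, and the covering property holds because inner points are dense.
\end{proof}

For $\lambda\in\Lambda$ regard $D_\lambda=\Omega^*\cap Y_\lambda^*$ as a compact set of $(q-1)$--planes in $U_\lambda$. It has non--empty interior by (3). Let $B_\lambda$ be the open set of $(p-1)$--planes in $U_\lambda$ transverse to $D_\lambda$. It contains $\pi_\lambda(\Omega)$ by (\ref{trans}). If $\lambda_1,\lambda_2\in\Lambda$ are opposite, then $\pi_{\lambda_2}$ acts on $Y^*_{\lambda_1}$ as the perspectivity. Applying (3) in both directions shows that
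\begin{equation}\label{persp}
\text{the perspectivity maps $D_{\lambda_1}$ onto $D_{\lambda_2}$, and $B_{\lambda_1}$ onto $B_{\lambda_2}$.}
\end{equation}
The next lemma deals with pairs which are not opposite.
\begin{lemma}\label{incid}
Let $\lambda_1,\lambda_2\in\Lambda$ satisfy $v_1\neq v_2$, $H_1\neq H_2$ and $v_2\subset H_1$. Then the line $(v_1+v_2)/v_1$ lies in no plane of $B_{\lambda_1}\cup\inter D_{\lambda_1}$, and the hyperplane $(H_1\cap H_2)/v_2$ contains no plane of $B_{\lambda_2}\cup\inter D_{\lambda_2}$.
\end{lemma}
\begin{proof}
As $p,q\geq2$, the map $\pi_{\lambda_1}$ is defined at generic planes $\xi\in\inter D_{\lambda_2}$ and $x\in\pi_{\lambda_2}(\Omega)$, and both images contain $v_2$. The image of $\xi$ is in $D_{\lambda_1}$, so it is transverse to $B_{\lambda_1}$. As $x\in\p\Omega$, its image is in $\ov{B}_{\lambda_1}$, so it is transverse to $\inter D_{\lambda_1}$ by (\ref{closure}). This proves the first statement, and the second is its dual.
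\end{proof}

\section{Holonomy and rigidity}\label{sec4}
\subsection{The construction in coordinates}
Fix $\lambda_0\in\Lambda$, use the coordinates of \S\ref{pairs}, and write $D$, $B$, $\pi$ for $D_{\lambda_0}$, $B_{\lambda_0}$, $\pi_{\lambda_0}$. Let $\Lambda_0$ be the set of pairs in $\Lambda$ opposite to $\lambda_0$. By (\ref{persp}) we have $D_\lambda=D$ and $B_\lambda=B$ for $\lambda\in\Lambda_0$.

\begin{lemma}\label{refl}
Let $\lambda_1,\lambda_2\in\Lambda_0$ have $\Delta u\neq0$ and $\Delta f\neq0$. Suppose that $\Delta u$ lies in, or $\Delta f$ vanishes on, a plane of $B\cup\inter D$. Then $\lambda_1,\lambda_2$ are opposite, and the pseudo--reflection (\ref{hol}) preserves $D$.
\end{lemma}
\begin{proof}
If $v_2\subset H_1$, the line and the hyperplane of Lemma \ref{incid} are $\Delta u\,\K$ and $\ker\Delta f$, contrary to the assumption. The case $v_1\subset H_2$ is the same. Now use (\ref{persp}).
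\end{proof}

Let $\mathcal W$ be the open set of $p$--planes $x$ such that $y=\pi(x)$ is defined and belongs to $B$. It contains $\Omega$, and its elements have the form
\begin{equation}\label{slice}
x=\{(gw+ts,\ w+us,\ s):w\in y,\ s\in\K\},\qquad t\in\K,\ u\in U,\ g\in y^*,
\end{equation}
where $u$ can be chosen freely in its class modulo $y$. If $x\in\mathcal W\cap Y_\lambda$ and $\lambda=(v,H)\in\Lambda$, then $v\neq v_0$ and $H\neq H_0$, and Lemma \ref{incid} excludes both $v\subset H_0$ and $v_0\subset H$. Therefore
\begin{equation}\label{cover}
\p\Omega\cap\mathcal W\subset\textstyle\bigcup_{\lambda\in\Lambda_0}Y_\lambda .
\end{equation}
The plane (\ref{slice}) contains $v_\lambda$ if and only if $u_\lambda-u\in y$ and $t_\lambda=t+g(u_\lambda-u)$. If it lies in $H_\lambda$, then $f_\lambda|_y=g$.

\begin{lemma}\label{supply}
Let $y\in\pi(\Omega)$.
\begin{enumerate}
\item The image of $\Lambda_0$ under $\lambda\mapsto(u_\lambda\bmod y,\ f_\lambda|_y)$ has non--empty interior in $U/y\oplus y^*$.
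\item If $y_1\subsetneq y$, there are $\lambda_1,\lambda_2\in\Lambda_0$ with $\Delta u\in y\setminus y_1$ and $\Delta f\neq0$.
\item If $y_2\supsetneq y$, there are $\lambda_1,\lambda_2\in\Lambda_0$ with $\Delta f|_y=0$, $\Delta f|_{y_2}\neq0$ and $\Delta u\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $x\in\Omega$ of the form (\ref{slice}). For all $(u',g')$ near $(u,g)$, the affine line obtained by varying $t$ meets $\Omega$. It is not contained in $\Omega$, so it meets $\p\Omega$, and (\ref{cover}) gives (1).

Let $\Lambda'$ be the set of $\lambda\in\Lambda_0$ with $u_\lambda\in u+y$. We have just seen that $f_\lambda$ is not constant on $\Lambda'$. If (2) fails, then any two elements of $\Lambda'$ whose $u_\lambda$ differ modulo $y_1$ have the same $f_\lambda$. Hence all the $u_\lambda$ are congruent modulo $y_1$. Choose the representative $u$ in this class, and a non--zero $\psi\in y^*$ which vanishes on $y_1$. Replacing $g$ by $g+s\psi$, $s\in\K$, gives an affine line through $x$. The condition that one of its planes contains $v_\lambda$, where $\lambda\in\Lambda_0$, does not depend on $s$, and it fails at $s=0$. By (\ref{cover}) the line misses $\p\Omega$, so it lies in $\Omega$. This is impossible, which proves (2). Statement (3) is its dual.
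\end{proof}

\subsection{The faces are balls}
\begin{prop}\label{ball}
There is a Hermitian form $h$ of signature $(p-1,q-1)$ on $U$ such that $B$ consists of the positive definite $(p-1)$--planes, and $D$ of the negative semi--definite $(q-1)$--planes.
\end{prop}
\begin{proof}
Let $\mathcal G\subset GL(U)$ be the stabiliser of $D$, with Lie algebra $\mathfrak h$. By Lemma \ref{limit} it acts properly on $B$ modulo scalars. Choose $y\in\pi(\Omega)$ on a principal orbit \cite{Pal}, and a positive definite Hermitian product on $U$ which the stabiliser of $y$ preserves up to scale. Let $\eta=y^\perp$, and let $*$ denote adjoints.

A pseudo--reflection in $\mathcal G$ which fixes $y$ is unitary, as it is the identity on its axis. Thus it acts on its centre by a unit scalar different from $1$. By Lemmas \ref{refl} and \ref{supply}, the centres of these pseudo--reflections which lie in $y$ span $y$, and those which lie in $\eta$ span $\eta$. So the stabiliser of $y$ fixes no non--zero vector of $T_yB=\Hom(y,\eta)$. At a principal point the stabiliser acts trivially on the normal space to the orbit. Hence the orbit is open, and $\mathfrak h$ maps onto $\Hom(y,\eta)$.

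Take unit vectors $e\in y$ and $e'\in\eta$ spanning the centres of two such pseudo--reflections $R$ and $R'$. Let $\mu$ and $\mu'$ be the averages of the adjoint action over the compact groups which they generate. The operator $(1-\mu)(1-\mu')$ preserves $\mathfrak h$, and projects $\mathfrak{gl}(U)$ onto $\Hom(e\K,e'\K)\oplus\Hom(e'\K,e\K)$. So for each $b\in\K$ the algebra $\mathfrak h$ contains an element
\[
A_b=e'\,b\,e^*+e\,\ov{Sb}\,e'^*,\qquad Sb\in\K .
\]
This element is unique, since the stabiliser of $y$ contains no non--trivial unipotent element. In particular $S$ is $\R$--linear.

We claim that $S$ is a positive scalar. The $A_b$ preserve the photon of planes $(y\cap e^\perp)+(e+e'z)\K$, where $z\in\K\cup\infty=S^m$ and $m=\dim_\R\K$. They act on it by the conformal vector fields
\[
b-z\,\ov{Sb}\,z=b+|z|^2Sb-2\langle Sb,z\rangle z .
\]
Some plane of the photon meets a plane of $\inter D$, so by (\ref{closure}) the orbit of $z=0$ is not dense.

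The brackets of these fields fix $0$, so they are rotations. Their dilation part is proportional to $\langle Sb,b'\rangle-\langle b,Sb'\rangle$, so $S$ is symmetric. Let $b_i$ be orthonormal eigenvectors of $S$, with eigenvalues $s_i$. The bracket of $A_{b_i}$ and $A_{b_j}$ is $\pm2(s_i+s_j)$ times the rotation of the plane of $b_i,b_j$, and it commutes with $S$ by the uniqueness of $A_b$. Hence $s_i=\pm s_j$. If $S=0$, the orbit is all of $\K$. If $S$ has $k\geq1$ negative eigenvalues, the fields generate $\mathfrak{so}(k+1)\oplus\mathfrak{so}(m-k,1)$, and the orbit is the complement of a sphere $S^{m-k-1}$. Both orbits are dense, so $S$ is a positive scalar $c(e,e')$.

Let $e''\in\eta$ be a unit vector spanning another centre. The bracket of the elements $A_1$ for $(e,e')$ and $(e,e'')$ fixes $y$ and has zero real trace, so it is skew--Hermitian. The Hermitian part of its $\eta$--block is
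\[
\tfrac12\big(c(e,e'')-c(e,e')\big)\,(e'e''^*+e''e'^*),
\]
so $c(e,e')=c(e,e'')$. In the same way $c$ does not depend on $e$. As the centres span, $\mathfrak h$ contains $A+cA^*$ for all $A\in\Hom(y,\eta)$.

These elements are skew for the form $h$ which equals the given product on $y$, and $-c$ times it on $\eta$. The group which they generate is transitive on the positive $(p-1)$--planes, and on the negative $(q-1)$--planes. Thus $B$ contains all positive planes, so the planes of $D$ are negative semi--definite. As $D$ is invariant, closed and has interior points, it contains all such planes. The description of $B$ follows.
\end{proof}

\subsection{The main theorem}
\begin{theo}\label{main}
Let $\K=\R,\C$ or $\HH$, and let $p,q\geq2$. Every proper almost--homogeneous domain in $\Gr_p(\K^{p+q})$ is a matrix ball.
\end{theo}
\begin{proof}
We shall show that $\Lambda_0$ consists of pairs $(v,v^\perp)$ for a single Hermitian form on $V$. Write $w^\dagger=h(w,\cdot)$ and $h(w)=h(w,w)$. For $\lambda\in\Lambda_0$ define $n\in U$ by $f=n^\dagger$.

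Take two pairs in $\Lambda_0$ such that $\Delta u$ and $\Delta n$ are non--zero, and are not both null. By Proposition \ref{ball}, Lemma \ref{refl} applies. The holonomy $R$ preserves the positive cone of $h$, so it preserves $h$ up to scale. If $\Delta u$ is not null, then $R$ preserves $\Delta u^\perp$, which must therefore be its axis. If $\Delta n$ is not null, then $R$ preserves the line orthogonal to its axis, which must therefore be its centre. In both cases $R$ is $h$--unitary, as it fixes a non--degenerate hyperplane pointwise. We conclude that for any two pairs in $\Lambda_0$
\begin{equation}\label{star}
\text{$\Delta u$ and $\Delta n$ are linearly dependent over $\K$, or both are null.}
\end{equation}

Let $\mathcal E\subset U\oplus U$ be the real Zariski closure of the set of points $(u_\lambda,n_\lambda)$. Condition (\ref{star}) is algebraic, so it holds on $\mathcal E$. Fix $y\in\pi(\Omega)$, and let $\eta$ be its $h$--orthogonal complement. By Lemma \ref{supply}(1), some irreducible component $\mathcal E'$ has Zariski dense image under the projection $(u,n)\mapsto(u_\eta,n_y)\in\eta\oplus y$. As $\mathcal E'\times\mathcal E'$ is irreducible, one of the alternatives in (\ref{star}) holds on all of it. This leaves three cases.
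\begin{enumerate}
\item[(a)] All $\Delta u$ and $\Delta n$ are null. By polarisation $\mathcal E'\subset N_1\times N_2$, where the $N_i$ are real affine subspaces on whose directions $\re h$ vanishes.
\item[(b)] They are always dependent, and $u(\mathcal E')$ lies in an affine $\K$--line $N_1$, with direction $\ell$. As $u$ is not constant, $n(\mathcal E')$ lies in a parallel line $N_2$. We can assume that $\ell$ is not null, as otherwise (a) holds.
\item[(c)] They are always dependent, and $u(\mathcal E')$ lies in no affine $\K$--line.
\end{enumerate}

We first exclude (a) and (b). In these cases the projections $N_1\to\eta$ and $N_2\to y$ are onto. They are also injective: in (a) because $y$ and $\eta$ are definite, and in (b) by dimension. Hence $\mathcal E'=N_1\times N_2$. In (a) it also follows that $p=q$, and that the direction of $N_1$ is its own orthogonal complement for $\re h$.

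Suppose that $(u,n)\in\mathcal E$ and $u\notin N_1$. In both cases $h(u-u')$ is a non--constant function of $u'\in N_1$, so we can choose $u'$ with $u-u'$ not null. Then (\ref{star}) gives $n-N_2\subset(u-u')\K$. In (a) this puts a non--zero null vector in a definite line. In (b) it gives $u-u'\in\ell$, so $u\in N_1$. Both are contradictions, so $u_\lambda\in N_1$ for all $\lambda\in\Lambda_0$. But $N_1\to\eta$ is injective, and this contradicts Lemma \ref{supply}(2).

So (c) holds. For three points of $\mathcal E'$ with non--collinear $u_i$, the scalars defined by $n_i-n_j=(u_i-u_j)c_{ij}$ are all equal. Any fourth value of $u$ is non--collinear with two of the $u_i$, so $n=uc+n_*$ on $\mathcal E'$, with constant $c$ and $n_*$. As the projection to $\eta\oplus y$ has Zariski dense image, $c\neq0$ and $\mathcal E'$ is the whole graph of this map. For any $(u,n)\in\mathcal E$, condition (\ref{star}) now gives $n-uc-n_*\in w\K$ for every non--null $w$. As $\dim U\geq2$, we get $\mathcal E=\mathcal E'$.

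After a linear change of the first coordinate on $V$ we have $f=u^\dagger$ on $\Lambda_0$. If $\Delta u$ is not null, the holonomy $R=1-\Delta u\,\rho^{-1}\Delta u^\dagger$ is unitary, which means that $2\re\rho=h(\Delta u)$. By (\ref{rho}) this reads
\[
2\re t_2-h(u_2)=2\re t_1-h(u_1).
\]
The set $u(\Lambda_0)$ is Zariski dense in $U$, so any two of its points have non--null differences with a third. Hence $2\re t-h(u)$ is constant on $\Lambda_0$, and after a translation of $t$ it vanishes. Every pair in $\Lambda_0$ is now of the form $(v,v^\perp)$ for the Hermitian form
\[
Q(t,u,s)=h(u)-2\re(\bar st),
\]
which has signature $(p,q)$.

By (\ref{cover}), $Q$ is degenerate on every plane of $\p\Omega\cap\mathcal W$. Choose $u\perp y$ in (\ref{slice}). The non--degenerate planes of $\mathcal W$ then form two connected open sets,
\[
2\re t<h(u)-|g|^2\qquad\text{and}\qquad2\re t>h(u)-|g|^2,
\]
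where $|g|$ is the norm dual to $h|_y$. The first is the matrix ball of $Q$. The domain $\Omega$ contains each of these two sets which it meets. The second contains the affine line $t=1$, $u=0$, $g\in\K\psi$ for any non--zero $\psi\in y^*$, so $\Omega$ misses it. Being open, $\Omega$ also misses its closure, which contains the degenerate planes of $\mathcal W$. Therefore $\Omega$ is the matrix ball of $Q$.
\end{proof}

Consider a closed connected manifold locally modelled on $\Gr_p(\K^{p+q})$, $p,q\geq2$, whose developing map has proper image. This image is quasi--homogeneous, and the developing map is a covering onto it \cite{Z}. By Theorem \ref{main} the image is a matrix ball, which is simply connected. The manifold is therefore a compact quotient of the symmetric space of $O(p,q)$, $U(p,q)$ or $Sp(p,q)$.

\subsection{The model and the remaining cases}\label{last}
For the matrix ball of $Q$ the set $\Lambda$ consists of all pairs $(v,v^\perp)$ with $v$ null. The faces $B_\lambda$ are the matrix balls of $v^\perp/v$, and the holonomies (\ref{hol}) are unitary pseudo--reflections. This is the configuration in which one recovers a polarity from a polar space inside a projective space \cite{BL}. That analogy suggested the use of perspectivities, although we have not needed any result about polar spaces.

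If $p=1$ the faces are points, and the holonomy imposes no condition. This is consistent with the flexibility of divisible domains in real projective space.

Together with Zimmer's result for non--maximal parabolic subgroups, which also holds for almost--homogeneous domains \cite{G1}, Theorem \ref{main} settles Conjecture 1.9 of \cite{G2} for all flag manifolds of $PGL(d,\K)$ other than projective spaces and their duals. We have not proved that conjecture in full. Our arguments do not cover the four families in Theorem \ref{theoB}, or the Nagano spaces other than the Grassmannians of Theorem \ref{main}, some of which are treated in \cite{G1,CG}.

\end{document}
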